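\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
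\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\pd}{\partial}
\newcommand{\e}{{\mathrm e}}
\newcommand{\lin}{^{\mathrm{lin}}}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\Ein{Ein}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Real{Re}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\newcommand\less\lesssim

\begin{document}

\title[Instability of anti-de Sitter space in vacuum]{Nonlinear instability of anti-de Sitter space\\ for the vacuum Einstein equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that anti-de Sitter (AdS) space is a Lyapunov unstable solution of the vacuum Einstein equations with reflecting boundary conditions, in every dimension $n+1\geq4$. More precisely, for each large~$m$ we construct Einstein metrics whose conformal infinity is the Einstein cylinder, which are initially arbitrarily close to AdS together with $m$~derivatives, and whose boundary stress tensor later becomes arbitrarily large in~$C^k$. Here $k=\lfloor m/3\rfloor+r_n$ and $r_n$ depends only on the dimension. With $m/2$ in place of $m/3$, the stress tensor becomes large in every conformal frame. No symmetry reduction is used. We also show that, in a suitable harmonic gauge, all perturbations of size~$\ep$ remain of that size for a time of order~$\ep^{-2}$, which is the time scale of the instability.
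\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S.intro}

The purpose of this paper is to show that anti-de Sitter (AdS) space is nonlinearly unstable as a solution of the $(n+1)$-dimensional vacuum Einstein equations
\begin{equation}\label{Einstein}
\Ric(g)=-ng\,,\qquad n\geq3\,,
\end{equation}
under the reflecting boundary condition that keeps the conformal infinity fixed. Let $M$ be the open unit ball of~$\RR^n$, with coordinates~$y$. We set $x:=(1-|y|^2)^{1/2}$ and regard $\overline M$ as the closed hemisphere with coordinates $(y,x)$. The AdS metric on $\RR\times M$ is
\[
g_0:=x^{-2}(-dt^2+|dy|^2+dx^2)\,.
\]
We denote by $\cB^m$ the space of functions that remain bounded after applying up to~$m$ of the vector fields
\[
V_0:=\pd_t\,,\qquad V_i:=\pd_{y_i}-y_i\,y\cdot\pd_y\,,
\]
which span the vector fields tangent to the boundary. We say that $g$ is {\em asymptotically AdS of order~$m$}\/ if the components of $x^{2-n}(g-g_0)$ in a smooth frame of $\RR\times\overline M$ are in~$\cB^m$, and the trace-free part of the restriction of this tensor to $\{x=\text{const}\}$ has a limit~$\cT$ as $x\to0$. The conformal infinity of~$g$ is then the Einstein cylinder $\RR\times\pd M$. Up to a constant factor, the {\em boundary stress tensor}\/~$\cT$ is the boundary value of the rescaled electric Weyl tensor~\cite{AD}, so it does not depend on the coordinates used in the interior. It vanishes for AdS. Our main result is the following:

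\begin{theorem}\label{T.main}
For each $n\geq3$ there is an integer $r_n$ with the following property. Given any integer $m\geq3r_n$ and any $\de>0$, there are $T>0$ and a solution~$g$ of~\eqref{Einstein} on $[-1,T]\times M$, asymptotically AdS of order~$m$, such that:
\begin{enumerate}
\item The metric is initially close to AdS with $m$ derivatives:
\[
\|x^{2-n}(g-g_0)\|_{\cB^m([-1,1]\times M)}<\de\,.
\]
\item It remains close to AdS with two derivatives:
\[
\|x^{2-n}(g-g_0)\|_{\cB^2([-1,T]\times M)}<\de\,.
\]
\item With $\Omega:=[T-4\pi,T]\times\pd M$ and $k:=\lfloor m/3\rfloor+r_n$,
\[
\|\cT\|_{C^k(\Omega)}>1/\de\,.
\]
\item With $k':=\lfloor m/2\rfloor+r_n$, and for every isometry~$\Phi$ of AdS, the stress tensor $\Phi_*\cT$ of $\Phi_*g$ satisfies
\[
\|\Phi_*\cT\|_{C^{k'}(\Phi(\Omega))}>1/\de\,.
\]
\end{enumerate}
\end{theorem}

Thus AdS is Lyapunov unstable in all H\"older or Sobolev topologies of high enough order, even if one allows the loss of almost two thirds of the derivatives. The last item shows that the growth is not a drift along the noncompact isometry group.

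The local theory for this problem is due to Friedrich~\cite{Friedrich} when $n=3$, and to Enciso and Kamran~\cite{EK} in all dimensions, the latter building on the Riemannian work of Graham and Lee~\cite{GL}. As noted in~\cite{EK}, these results are local in time even for small data, and AdS is not expected to be stable. Indeed, Dafermos and Holzegel~\cite{DH} conjectured in 2006 that AdS is nonlinearly unstable for~\eqref{Einstein}, and that arbitrarily small perturbations can form black holes (see also~\cite{Anderson}). Bizo\'n and Rostworowski~\cite{BR} gave numerical evidence, for a spherically symmetric scalar field, of a transfer of energy to high frequencies on the time scale~$\ep^{-2}$, where $\ep$ is the amplitude. Dias, Horowitz and Santos~\cite{DHS} found the corresponding resonances in formal perturbation theory for the four-dimensional vacuum equations.

The closest rigorous results concern model problems. Moschidis proved the formation of trapped spheres in spherical symmetry, for null dust with an inner mirror~\cite{M1} and for massless Vlasov matter~\cite{M2}, from data that are small in a scale-invariant norm of low regularity. Kehle and Moschidis~\cite{KM} recently proved the inflation of $H^s$~norms, in the sense of~\cite{CKSTT}, for a cubic quasilinear scalar equation on a fixed Schwarzschild--AdS background. In the opposite direction, long-time stability of periodic solutions is known for semilinear equations on AdS~\cite{CS}. We are not aware of an earlier proof of nonlinear instability of AdS for the four-dimensional vacuum equations, which admit no reduction to $1+1$ dimensions. The lower bound $c\ep^{-2}$ for the lifespan without symmetry (Theorem~\ref{T.lifespan}) also appears to be new.

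We should make clear what is not proved here. Theorem~\ref{T.main} establishes instability, but not the formation of black holes. The order of the norm that grows increases with~$m$, and our metrics have finite, though arbitrarily high, regularity. The data are special; in particular, they are highly boosted.

In the language of the AdS/CFT correspondence, $\cT$ is the expectation value of the stress tensor of the boundary theory. The theorem says that this quantity can develop fine structure out of an arbitrarily weak excitation of the vacuum, without any external driving.

\section{Strategy of the proof}\label{S.strategy}

Here we describe the mechanism behind Theorem~\ref{T.main} and indicate where each part of the argument is carried out.

The instability comes from the interaction of two gravitational waves. The first is a lowest normal mode of amplitude~$\ep$. The second, which we call the probe, is much weaker and is concentrated at $t=0$ within a distance $1/\La$ of a boundary point. In the linear theory the probe refocuses at this point after each period. However, the gravitational field of the first wave delays it by an amount of order~$\ep^2$ per period, and the delay depends on the direction. Hence after a time of order $\ep^{-2}$ the probe does not focus at any boundary point. Let us now apply an isometry that magnifies a neighborhood of the initial focus by $\ga:=\La^{1/2}$, and therefore compresses most of the boundary by the same factor. In the new frame both waves have frequency~$\ga$ initially, while the probe has frequency $\ga^3$ in the end. One then takes $\ep\approx\ga^{-m}$. Time delays and blueshifts between beams are also behind the spherically symmetric mechanisms of~\cite{DFLY,M1,M2}.

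A first difficulty is that, in the usual DeTurck gauge, the equations are not diagonal at the boundary~\cite{EK}. A second one is that they are quasilinear and quadratic, so energy estimates only reach times of order~$\ep^{-1}$ and a naive normal form loses derivatives. A third one is that the data must satisfy the constraints and the corner conditions to high order, with sharp dependence on~$\ga$. We proceed as follows.\smallskip

\noindent{\em Step 1: The modified Einstein equation.} In Sections~\ref{S.cone} and~\ref{S.Sobolev} we use harmonic coordinates on the Ricci-flat cone over~$g$. This yields a diagonal system, which can be viewed as a wave equation on $\RR\times\Sph^{2n+1}$. We return to~\eqref{Einstein} in Section~\ref{S.back}.\smallskip

\noindent{\em Step 2: Long-time estimates.} There are no quadratic resonances (Section~\ref{S.free}). In Section~\ref{S.resonant} we deduce that the energy changes by a factor $1+O(\ep^2)$ in each period.\smallskip

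\noindent{\em Step 3: The time delay.} In Section~\ref{S.linear} we show that high frequencies evolve under a scalar pseudodifferential operator of order one. In Section~\ref{S.delay} we prove that its symbol is not zero.\smallskip

\noindent{\em Step 4: Growth.} In Section~\ref{S.growth} we follow the Killing derivatives of the probe and transfer the resulting lower bound to~$\cT$.\smallskip

The data are constructed in Appendix~\ref{A.data}, and Appendix~\ref{A.comm} contains some commutator estimates. Throughout, $r$ denotes an integer that depends only on~$n$ and may change from line to line. Implicit constants may depend on the number of derivatives, but not on~$\ep$ or~$\ga$.

\section{The modified Einstein equation on the cone}\label{S.cone}

The gauge that we use combines three known devices: the Ricci-flat cone~\cite{FG}, the eigenfunctions of linear growth of~\cite{Lee95}, and the use of ambient components for tensors on AdS~\cite{Fronsdal}.

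Let $\eta$ be the flat metric of $\RR^{n,2}$, with orthonormal basis $e_0,\dots,e_{n+1}$, where $e_0$ and $e_{n+1}$ are timelike. We parametrize the universal cover of $\{X\cdot X<0\}$ by
\[
X=RY\,,\qquad Y:=(\sin t,y,\cos t)\,.
\]
With $\rho:=(-X\cdot X)^{1/2}=Rx$ one has $\eta=-d\rho^2+\rho^2g_0$. We also set
\[
Z:=ie_0-e_{n+1}\,,\qquad \zeta:=Z\cdot X=R\,\e^{-it}\,.
\]
The Killing fields of AdS are spanned by $K_{ab}:=(a\cdot X)\pd_b-(b\cdot X)\pd_a$ with $a,b\in\RR^{n,2}$. Over the smooth functions, they generate the same vector fields as $V_0,\dots,V_n$.

A metric~$g$ solves~\eqref{Einstein} if and only if $-d\varrho^2+\varrho^2g$ is Ricci flat. We therefore look for metrics~$G$ whose components are homogeneous of degree zero, and write
\[
G^{AB}=\eta^{AB}+H^{AB}\,,\qquad H=x^nf\,.
\]
The conditions that the coordinates be harmonic and that $G$ be a cone are the {\em constraints}
\begin{equation}\label{constraints}
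W^A:=G^{CD}\Ga^A_{CD}=0\,,\qquad \cF:=d(G_{AB}X^AdX^B)=0\,.
\end{equation}
Bochner's formula for the coordinate functions gives
\begin{equation}\label{Bochner}
\Ric(G)^{AB}-\nabla^{(A}W^{B)}=\tfrac12G^{CD}\pd_C\pd_DH^{AB}-G^{CE}G^{DF}\Ga^A_{CD}\Ga^B_{EF}\,.
\end{equation}
The modified Einstein equation is the vanishing of the right hand side. It is invariant under $O(n,2)$.

With $\nu:=y\cdot\pd_y$, a direct computation shows that
\begin{equation}\label{Kelvin}
\square_\eta(\rho^{2d-n}R^{-d}f)=-\rho^{2d-n}R^{-d-2}\big(\pd_t^2+(\nu+d)^2-\De_y\big)f\,.
\end{equation}
The operator $\De_y-\nu^2-2d\nu$ is the Laplacian of the sphere $\Sph^{2d+1}=\{|y|^2+|z|^2=1\}$ acting on functions of~$y$, and $x=|z|$. (A similar lift is used in~\cite{Bachelot}.) Taking $d=n$, we regard $f$ as an $O(n+2)$-invariant function on $\RR\times\Sph^{2n+1}$ and set
\[
N:=(n^2-\De_{\Sph^{2n+1}})^{1/2}\,,\qquad L:=\pd_t^2+N^2\,.
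\]
The eigenvalues of~$N$ are the integers $k\geq n$. The corresponding invariant eigenfunctions are the polynomials in~$y$ of degree $k-n$ that are orthogonal to those of lower degree with respect to $x^ndy$. They have the parity of their degree.

Let $\cD^j$ be the class of operators that are $x^{-j}$ times a polynomial of degree at most~$j$ in the smooth vector fields of $\RR\times\overline M$ that vanish at the boundary. We write $\bD$ and $\bD^2$ for generic elements of $\cD^1$ and $\cD^2$. Their coefficients are smooth and periodic in~$t$, or belong to a space~$\cB^l$ when they depend on a solution. These classes are stable under commutation with the~$V_a$, and $x\bD$ is a first order operator in the~$V_a$. On homogeneous functions, at $R=1$,
\begin{equation}\label{pdA}
\pd_A=Y_A\nu+b_A\,,\qquad x^2\nu=y^iV_i\,,
\end{equation}
where $b_A$ is of first order in the~$V_a$. Hence $\pd_A\in x^{-1}\cD^1$, and the modified Einstein equation has the form
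\begin{equation}\label{eqf}
Lf=\cN(f)=x^{n-2}\big(f\,\bD^2f+a(H)\,\bD f\,\bD f\big)
\end{equation}
with $a$ analytic near~$0$. The first term is $x^{-n}H^{CD}\pd_C\pd_D(x^nf)$, so the second derivatives are contained in the scalar operator
\[
L_f:=L-x^{-n}H^{CD}\pd_C\pd_D\,x^n\,.
\]
We denote by $Q$ and $Q_3$ the symmetric multilinear forms given by the quadratic and cubic parts of~$\cN$.

Isometries and Killing fields act on~$f$ through $H=x^nf$. We write $Kf$ for the action on each component and $\cL_Kf$ for the Lie derivative; they differ by a constant matrix. Notice that $LK=K'L$, where $K'-K$ is a smooth function.

We say that $f$ is {\em adapted}\/ if $f^{AB}Y_B$ is proportional to~$Y^A$ modulo $x^2\cB^j$, with $j$ as large as needed. This condition is invariant under isometries.

\begin{lemma}\label{L.adapted}
Let $f\in\cB^{j+2}$.
\begin{enumerate}
\item If $W=0$, then $f^{AB}Y_B-\frac12Y^A\tr f\in x^2\cB^j$, so $f$ is adapted.
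\item With adjoints taken with respect to $x^ndy\,dt$, one can write
\begin{equation}\label{split}
x^{-n}H^{CD}\pd_C\pd_D\,x^n=\al L+V_a^*\be^{ab}V_b+\bD\,,
\end{equation}
where $\al$ and $\be^{ab}=\be^{ba}$ are in $x^{n-2}\cB^j$. If $f$ is adapted, they are in $x^n\cB^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $W^A=-\pd_BH^{AB}+\frac12\pd^A\tr H+O(x^{2n-2})$. By~\eqref{pdA}, $W=0$ implies that $\nu(H^{AB}Y_B-\frac12Y^A\tr H)\in x^n\cB^j$. Since $\nu=-|y|^2x^{-1}\pd_x$, integration from $x=0$ gives~(i).

At the level of principal symbols,
\[
H^{CD}\pd_C\pd_D=H(Y,Y)\nu^2+2H(Y,b)\nu+H(b,b)\,,\qquad x^2\nu^2=\pd_t^2-L-\textstyle\sum_iV_i^2\,,
\]
and $Y\cdot b=x^2\nu$. This gives the principal part of~\eqref{split}. If $f$ is adapted, then $H(Y,Y)=O(x^{n+2})$ and $H(Y,b)=O(x^{n+2})\nu+O(x^{n+2})b$, which gains a factor~$x^2$. The remainder is a first order operator in $x^{n-2}\cD^2$, so it belongs to~$\cD^1$.
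\end{proof}

\section{Adapted Sobolev spaces and local estimates}\label{S.Sobolev}

Let $\|\cdot\|$ be the norm of $\cH:=L^2(M,x^ndy)$, which is the space of invariant $L^2$ functions on $\Sph^{2n+1}$, and let $\cH^s:=N^{-s}\cH$. The set $\{x=0\}$ has codimension $n+2\geq5$ in the sphere. Hence, by the inequalities of Hardy and Rellich, the operators in $\cD^j$ without time derivatives map $\cH^j$ to~$\cH$ for $j=1,2$. At a fixed time we define
\begin{gather*}
\|f\|_0:=\sum\|\bD f\|\approx\|\pd_tf\|+\|Nf\|\,,\qquad \|f\|_s:=\sum_{|\al|\leq s-1}\|\bD^2V^\al f\|\,,\\
\|F\|_s':=\sum_{|\al|\leq s}\|V^\al F\|\,,\qquad |f|_j:=\sum_{|\al|\leq j}\|V^\al f\|_{L^\infty}\,,
\end{gather*}
where $\bD$ and $\bD^2$ run over finite sets of generators. These norms only depend on the jet of~$f$ at that time, which we denote by~$f(t)$.

\begin{lemma}\label{L.fixed}
At any fixed time:
\begin{enumerate}
\item $|x^{n/2-1}f|_{s-r}\less\|f\|_s\less|f|_{s+1}$.
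\item $\|f\|_s\less\|\pd_t^sf\|_0+\|Lf\|'_{s-1}$.
\item If $a<n$, $b>-n$ and $b\neq0$, then
\[
|x^{-\min(b,0)}f|_j\less|x^af|_{j+r}+|x^{2-b}Lf|_{j+r}\,.
\]
When $b>0$, $f$ has a boundary value of class~$C^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality in~(i) is the Sobolev embedding in the variables $(\log x,y/|y|)$, and the second holds because $x^{-2}\in\cH$.

By elliptic regularity on the sphere, for any Killing field~$K$ we have
\[
\|u\|_0+\|Ku\|_0\less\|u\|_1\less\|\pd_tu\|_0+\|Lu\|\,.
\]
We apply this to $u=K^\al\pd_t^jf$. Since $LK=K'L$ and $[\pd_t,K]$ is again Killing, (ii) follows by induction on~$|\al|$.

Near the boundary, $x^2L$ equals $-(x\pd_x+n)\,x\pd_x$ plus $x^2$ times a second order operator in the~$V_a$. If $f=O(x^{-a})$ with $a<n$, the solution $x^{-n}$ of the homogeneous ODE is excluded. Integrating from $x=0$ gives $x\pd_xf=O(x^c)$ with $c:=\min(b,2-a)$. Decreasing $c$ slightly if it is zero, we get $f=O(x^{\min(c,0)})$. Iteration yields~(iii).
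\end{proof}

We fix an integer $r_0$ that is large compared with the losses of derivatives in this section and the next two. We set $s_0:=2r_0$ and $s^\flat:=\lfloor s/2\rfloor+r_0$, so that $s_0\leq s^\flat\leq s$ when $s\geq s_0$. A jet $f(0)$ with $\|f(0)\|_s<\infty$ is {\em compatible}\/ if it satisfies~\eqref{eqf} to order $s-1$ at $t=0$.

\begin{proposition}\label{P.local}
For each $s\geq s_0$ there is $\ep_s>0$ such that any compatible jet with $\|f(0)\|_{s_0}\leq\ep_s$ extends to a unique solution of~\eqref{eqf} for $|t|\leq6\pi$ with $\|f(t)\|_s$ bounded. If $\|f(0)\|_{s^\flat}\leq\ep_s$, then
\begin{equation}\label{local}
\|f(t)\|_s+|f(t)|_{s-r}\less\|f(0)\|_s\,.
\end{equation}
\end{proposition}

\begin{proof}
The function $x^2\cN(f)$ is $x^{n-2}$ times a sum of products of two factors $V^\al f$, so it is bounded by Lemma~\ref{L.fixed}(i). Applying Lemma~\ref{L.fixed}(iii) first with $b=-\frac14$ and then with $b=\frac14$, we get $|f|_{s-r}\less\|f\|_s$.

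When~\eqref{eqf} is differentiated, we estimate the factor with fewer derivatives in~$L^\infty$, using that $x\,\bD u\,\bD v=(x\bD u)\bD v$ and $x\,v\,\bD^2u=(x^2\bD^2u)(v/x)$. This gives
\begin{equation}\label{product}
\|\cN(f)\|'_{s-1}+\sum_{|\al|\leq s}\|L_fK^\al f\|\less|f|_{s/2+2}\,\|f\|_s\,.
\end{equation}
The principal coefficients of $L_f$ are Lipschitz on the sphere and its lower order terms are in~$\cD^1$, so the usual energy estimate holds in the norm $\|\cdot\|_0$. Applying it to $\pd_t^sf$ and using Lemma~\ref{L.fixed}(ii), we obtain~\eqref{local}, first with $s^\flat$ and then with~$s$. If only $\|f\|_{s_0}$ is small, one argues by induction on~$s$, using that
\[
\|\cN(f)\|_{s-1}'\leq C|f|_0\|f\|_s+C(|f|_{s/2+2})\|f\|_{s-1}\,.
\]

The same estimates hold for the linear equations obtained by freezing $a(H)$ and the first factor of each product in~\eqref{eqf}. Existence and uniqueness then follow from the standard iteration for mixed problems~\cite{DHr}, in which one differentiates in~$t$, recovers the other derivatives from the elliptic estimate, and obtains a contraction in $\|\cdot\|_0$.
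\end{proof}

We will see in Theorem~\ref{T.back} that the constraints~\eqref{constraints} propagate, and that the stress tensor of the resulting Einstein metric is
\[
\cT[f]:=-f_{AB}\,dY^AdY^B\big|_{\RR\times\pd M}\,.
\]
On adapted tensors, the map $f\mapsto\cT[f]$ commutes with isometries.

\section{Free solutions}\label{S.free}

A {\em free solution}\/ is a solution of $Lu=0$. It is $2\pi$-periodic in~$t$. We identify a function~$v$ on~$M$ with the positive frequency solution $\e^{itN}N^{-1}v$, and also with the real solution $u=2\Real\e^{itN}N^{-1}v$. Then $\|u\|_s\approx\|N^sv\|$, and we take the latter as the norm of a free solution for all real~$s$. An operator has {\em order~$j$}\/ if it maps $\cH^s$ to $\cH^{s-j}$ in the range of~$s$ under consideration.

Since $y_i$ shifts the eigenvalues of~$N$ by $\pm1$,
\[
\hat y_i(t):=\e^{-itN}y_i\,\e^{itN}=y_i\cos t-i[N,y_i]\sin t\,.
\]
The Killing field $E:=\pd_t$ acts on~$v$ as $iN$, and the boost that equals $y_i\pd_t$ at time~$t$ acts as $iN\hat y_i(t)$.

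Let $\Psi_0$ be the algebra of invariant classical pseudodifferential operators of order zero on $\Sph^{2n+1}$ whose principal symbol is a polynomial in those of the $\hat y_i(t)$. It contains $V_iN^{-1}$, and it is generated by the operators $KN^{-1}$ and those of order~$-1$. Let $\Psi$ be its closure in the operator norm of~$\cH$. The symbols of the $\hat y_i(t)$ separate the $O(n+2)$-orbits in the cosphere bundle. So, by the Stone--Weierstrass theorem, $\Psi$ contains all invariant classical operators of order zero and all continuous functions of~$y$.

We will only need symbols over the point $y=e_n$. There, an invariant symbol is a function of the components $\om=(\om_1,\dots,\om_{n-1})$ of the unit covector along $y_1,\dots,y_{n-1}$. Testing with invariant functions that concentrate at~$e_n$ shows that this function is bounded by the operator norm. We thus obtain a continuous homomorphism
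\[
\si:\Psi\to C^0(\{|\om|\leq1\})
\]
that vanishes on compact operators.

\begin{lemma}\label{L.trace}
Free solutions satisfy $\|u\|_s\less\|u\|_{C^{s+r}(\RR\times\pd M)}$. Multiplication of the boundary value by $X^A/\zeta=\e^{it}Y^A$ defines commuting operators $\sX^A$ of order zero on positive frequency solutions. They satisfy $Z\cdot\sX=1$, and $[K,\sX^A]$ has order zero for any Killing field~$K$.
\end{lemma}

\begin{proof}
An orthogonal basis of positive frequency solutions is given by
\[
\e^{ikt}\,h_l(y)\,P_j^{(n/2,\,l+n/2-1)}(2|y|^2-1)\,,\qquad k=n+2j+l\,,
\]
where $h_l$ is a homogeneous harmonic polynomial of degree~$l$ and $P_j$ is a Jacobi polynomial. By the classical formulas for the norm of $P_j$ and for $P_j(1)$, the ratio of the squared $L^2$ norms in the interior and on the boundary is comparable to $k^{-1-n/2}(j+1)^{-n/2}$. This proves the estimate. Multiplication by $\e^{it}y_i$ sends $(j,l)$ to $(j,l+1)$ and $(j+1,l-1)$, and multiplication by $\e^{2it}$ sends it to $(j+1,l)$. These shifts change the ratio by a bounded factor. Finally, $K(X^A/\zeta)$ is a polynomial in the functions $X^B/\zeta$.
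\end{proof}

For a tensor-valued free solution we define
\[
\widetilde u^{AB}:=(\de^A_C-\sX^AZ_C)(\de^B_D-\sX^BZ_D)\,u^{CD}\,.
\]
This operation has order zero and commutes with Killing fields up to operators of order zero. Moreover,
\begin{equation}\label{puregauge}
u-\widetilde u=\sX\otimes\xi+\xi\otimes\sX\,,\qquad\|\xi\|_s\less\|u\|_s\,.
\end{equation}

\begin{lemma}\label{L.physical}
Let $u$ be a free solution.
\begin{enumerate}
\item There is an adapted free solution $u'$ with
\[
\|u-u'\|_s\less\|uY-\tfrac12Y\tr u\|_{C^{s+r}(\RR\times\pd M)}\,.
\]
\item If $u$ is adapted, then $\|\widetilde u\|_0\less\|\cT[u]\|_{C^r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Free solutions are regular functions of~$y$ up to $|y|=1$, so they are adapted as soon as $uY$ is proportional to~$Y$ on the boundary. For~(i), set $\xi:=u\sX-\frac12\sX\tr u$ and
\[
u':=u-Z\otimes\xi-\xi\otimes Z+(\sX\cdot\xi)\,Z\otimes Z\,.
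\]
Then $u'\sX=\frac12\sX\tr u$, and Lemma~\ref{L.trace} gives the bound.

The boundary value of $\widetilde u$ is obtained by evaluating the positive frequency part of~$u$ on vectors orthogonal to~$Y$. These are spanned by~$Y$ and the vectors tangent to $\RR\times\pd M$, and $Y$ does not contribute when $u$ is adapted. The frequencies of~$u$ have size at least~$3$ and the factors $dY$ shift them by at most~$2$. Hence the boundary value of $\widetilde u$ is a linear function of the positive frequency part of $\cT[u]$, with smooth coefficients, and (ii) follows from Lemma~\ref{L.trace}.
\end{proof}

The next lemma says that there are no quadratic resonances.

\begin{lemma}\label{L.nonres}
Let $u_1,u_2,u_3$ be scalar free solutions and $h_j:=x^nu_j$. Then
\[
\int_0^{2\pi}\!\!\int_M h_1\,\pd_Ah_2\,\pd_Bh_3\,x^{-n}dy\,dt=\int_0^{2\pi}\!\!\int_M h_1h_2\,\pd_A\pd_Bh_3\,x^{-n}dy\,dt=0\,.
\]
\end{lemma}

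\begin{proof}
The map $X\mapsto-X$ multiplies each $h_j$ by $(-1)^n$, which settles the case of odd~$n$. Let $n\geq4$ be even. We can assume that each $u_j$ is a single mode. The integrands are the restrictions to $R=1$ of homogeneous functions of degree $-n-2$, with $\rho^{-n}$ in place of~$x^{-n}$. We can therefore integrate by parts in~$\pd_A$; the boundary terms are $O(x^{2n-2})$ and vanish.

Two of the modes have frequencies of the same sign, say positive. We integrate by parts until the remaining mode~$u$ carries no derivatives. A positive frequency mode satisfies $h_j=\rho^nU_j$ with $U_j$ a polynomial in $X^1,\dots,X^n$, $\bar\zeta$ and $\zeta^{\pm1}$. The same is true of $\rho^{n-4}$. So the integral is $\iint u\,q\,x^ndy\,dt$, where $q$ is a sum of monomials of degree $-n-2$:
\[
X^\al\,\bar\zeta^{\,b}\,\zeta^{-n-2-|\al|-b}\big|_{R=1}=y^\al\,\e^{i(n+2+|\al|+2b)t}\,,\qquad b\geq0\,.
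\]
The time integral vanishes unless $u$ has degree $|\al|+2b+2$, and in that case $u$ is orthogonal to~$y^\al$.
\end{proof}

\section{The resonant approximation}\label{S.resonant}

For a periodic function~$F$ we set
\[
\cE F:=\int_0^{2\pi}\frac{\sin((t-t')N)}N F(t')\,dt'\,,\quad \cG F:=\int_0^{2\pi}\vt(t-t')\frac{\sin((t-t')N)}NF(t')\,dt'\,,
\]
where $\vt$ is the odd periodic function equal to $\frac12-\frac t{2\pi}$ on $(0,2\pi)$. The operator $\cG$ is symmetric, and $L\cG F=F$ whenever $\cE F=0$. By Lemma~\ref{L.nonres}, $\cE Q(u_1,u_2)=0$ for all free solutions. We define a symmetric trilinear map on free solutions by
\[
\cC(u,u,u):=\cE\big(2Q(u,\cG Q(u,u))+Q_3(u,u,u)\big)\,.
\]
This is the analog of the resonant systems of~\cite{BBGLL,CEV}. It is not affected if one adds a free solution to $\cG Q(u,u)$, so it is equivariant under isometries.

\begin{proposition}\label{P.period}
Let $f$ solve~\eqref{eqf}, with $\mu:=\sup_t\|f(t)\|_s$ small. There are free solutions $u^j$ such that, for $|t-2\pi j|\leq4\pi$,
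\begin{gather}
\|f-u^j\|_{s-1}+|f-u^j|_{s-r}\less\mu^2\,,\label{f-u}\\
\|u^{j+1}-u^j-\cC(u^j,u^j,u^j)\|_{s-r}\less\mu^4\,.\label{recursion}
\end{gather}
\end{proposition}

\begin{proof}
Let $\chi$ be a smooth function equal to $0$ for $t\leq-1$ and to $1$ for $t\geq1$, and let $\chi_j:=\chi(t-2\pi j)$. Denoting by $\cG_\pm$ the retarded and advanced inverses of~$L$, we set
\[
u^j:=f-\cG_j\cN(f)\,,\qquad \cG_j:=\cG_+\chi_j+\cG_-(1-\chi_j)\,.
\]
Then~\eqref{f-u} follows from~\eqref{product}, the energy estimate and Lemma~\ref{L.fixed}. Iterating once, $f=u^j+\cG_jQ(u^j,u^j)+O(\mu^3)$, and $\cG_jQ(u^j,u^j)$ differs from $\cG Q(u^j,u^j)$ by a free solution. We insert this in
\[
u^{j+1}-u^j=(\cG_+-\cG_-)\big((\chi_j-\chi_{j+1})\cN(f)\big)\,.
\]
On periodic functions, $(\cG_+-\cG_-)(\chi_j-\chi_{j+1})=\cE$, so we obtain~\eqref{recursion}.
\end{proof}

Since~\eqref{recursion} loses derivatives, it gives no a priori bounds. These will follow from the next lemma. Its point is that quadratic expressions change by $O(\ep)$ in a period, although the functions themselves may change by $O(1)$ in the energy norm. We use the classes of operators $\cA$ and~$\cZ$ of Appendix~\ref{A.comm}.

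\begin{lemma}\label{L.Egorov}
Suppose that $W=0$ and $|f|_r\leq\ep$ on $[0,2\pi]$, with $\ep$ small. Let $w$ satisfy $\|w\|_0\leq1$ and $\|L_fw\|\leq\ep$ there, and let $w_0$ be the free solution with the same Cauchy data at $t=0$. Let $w',w_0'$ be another such pair. If $\bD,\bD'\in\cD^1$ have coefficients bounded in~$\cB^2$, then
\[
\bigg|\int_0^{2\pi}\big(\langle\bD w,\bD'w'\rangle-\langle\bD w_0,\bD'w_0'\rangle\big)\,dt\bigg|\less\ep\,.
\]
\end{lemma}

\begin{proof}
We use~\eqref{split} and divide by the coefficient of~$\pd_t^2$. By Lemma~\ref{L.comm}(i),
\[
\pd_t^2w+2i\,\Xi_1N\pd_tw+(1+\Xi_2)N^2w=O(\ep)\quad\text{in }\cH\,,
\]
where $\Xi_1,\Xi_2$ are self-adjoint and, together with their time derivatives, are $O(\ep)$ in~$\cZ$. Define $\la_\pm:=-\Xi_1\pm(1+\Xi_2+\Xi_1^2)^{1/2}$ by a power series in~$\cZ$. By~\eqref{commZ}, the operator above equals $(\pd_t-i\la_\pm N)(\pd_t-i\la_\mp N)$ up to errors of the same size. Therefore $v_\pm:=\e^{\mp itN}(\pd_t-i\la_\mp N)w$ satisfies
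\begin{equation}\label{halfwave}
\pd_tv_\pm=i\,\Xi_\pm Nv_\pm+O(\ep)\,,
\end{equation}
with $\Xi_\pm$ self-adjoint and $O(\ep)$ in~$\cZ$. The functions $(1+hN)^{-1}v_\pm$ satisfy~\eqref{halfwave} uniformly in $h>0$, so we may compute as if $v_\pm\in\cH^1$.

Up to $O(\ep)$, the Cauchy data of~$w$ at time~$t$ are those of the free solution with amplitudes $v_\pm(t)$. Hence $\int\langle\bD w,\bD'w'\rangle\,dt$ is, up to $O(\ep)$, a sum of four terms $\int\langle b(t)v(t),v'(t)\rangle\,dt$ with $v\in\{v_+,v_-\}$ and $v'\in\{v'_+,v'_-\}$. The integral for $w_0,w_0'$ is obtained by freezing $v,v'$ at $t=0$. With $B(t):=\int_t^{2\pi}b$, the difference is
\[
\int_0^{2\pi}\big(\langle B\pd_tv,v'\rangle+\langle Bv,\pd_tv'\rangle\big)\,dt=i\int_0^{2\pi}\langle(B\,\Xi N-N\Xi'B)v,v'\rangle\,dt+O(\ep)\,,
\]
where $\Xi,\Xi'$ are the corresponding operators in~\eqref{halfwave}.

If the two signs agree, then $\Xi=\Xi'$ and $B\in\cA$ by Lemma~\ref{L.comm}(ii), so the integrand is $O(\ep)$ by~\eqref{commZ}. If they differ, then $b=\e^{\pm itN}b_0(t)\e^{\pm itN}$, where $b_0$ and $\pd_tb_0$ are bounded on $\cH^s$ for $|s|\leq1$ by the inequalities of Hardy and Rellich. Integrating $\pd_tb$, we see that $B_1:=NB+BN$ is bounded on these spaces too. Now
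\[
BN=\int_0^\infty N^{1/2}\e^{-hN}\,(N^{-1/2}B_1N^{1/2})\,N^{1/2}\e^{-hN}\,dh
\]
is bounded by the Cauchy--Schwarz inequality, and likewise~$NB$. The integrand is again $O(\ep)$.
\end{proof}

For quasilinear Klein--Gordon equations with smooth coefficients on spheres, long-time bounds have been obtained through normal forms~\cite{Delort}. In our setting we have the following:

\begin{theorem}\label{T.lifespan}
For each $s\geq s_0$ there is $c>0$ such that the following holds. Let $f(0)$ be a compatible jet that satisfies the constraints~\eqref{constraints} to first order, with $\|f(0)\|_{s^\flat}\leq\ep\leq c$. Then the solution exists for $|t|\leq c\ep^{-2}$, and $\|f(t)\|_s\less\|f(0)\|_s$ there.
\end{theorem}

\begin{proof}
Let $\mu:=\|f(0)\|_s$ and $w:=\pd_t^sf$. On $[0,2\pi]$,
\[
\frac12\frac d{dt}\big(\|\pd_tw\|^2+\|Nw\|^2\big)=\langle\pd_t^sQ(f,f),\pd_tw\rangle+O(\ep^2\mu^2)\,,
\]
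because the terms of higher degree in~$\cN$ are semilinear. As $[\pd_t,\pd_A]$ is a constant combination of the~$\pd_B$, the function $\pd_t^sQ(f,f)$ is a sum of terms $Q'(\pd_t^jf,\pd_t^lf)$ with $j\leq l$ and $j+l\leq s$. Lemma~\ref{L.nonres} applies to each of the bilinear forms~$Q'$.

The only term with too many derivatives is $\langle(L-L_f)w,\pd_tw\rangle$. Integrating by parts, it equals $\frac d{dt}e(f;w,w)$ plus terms that are quadratic in $\bD w$, where $|e(f;w,w)|\less\ep\|w\|_0^2$. By Lemma~\ref{L.fixed}(ii), the energy
\[
E_s:=\tfrac12\big(\|\pd_tw\|^2+\|Nw\|^2\big)-e(f;w,w)
\]
is comparable to $\|f\|_s^2$, and
\[
E_s(2\pi)-E_s(0)=\cI(f;f,f)+O(\ep^2\mu^2)\,.
\]
Here $\cI(\vp;f,f)$ is a sum of integrals $\int_0^{2\pi}\langle\bD K^\al f,\bD'K^{\al'}f\rangle\,dt$ with $|\al|,|\al'|\leq s$, whose coefficients are linear in the derivatives $V^\be\vp$ of order at most $s/2+2$. If $\vp$ and $u$ are free, then $\cI(\vp;u,u)=0$, by periodicity and Lemma~\ref{L.nonres}.

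Let $\vp$ be the free solution $u^0$ of Proposition~\ref{P.period}. By~\eqref{f-u} with $s^\flat$ in place of~$s$, we have $\cI(f;f,f)=\cI(\vp;f,f)+O(\ep^2\mu^2)$. By~\eqref{product} and Lemma~\ref{L.Egorov}, we make the same error if we replace each $K^\al f$ by the free solution with the same Cauchy data. Finally, let $u$ be the free solution for which $\pd_t^su$ has the Cauchy data of~$w$. Lemma~\ref{L.fixed}(ii) gives $\|f(0)-u(0)\|_s\less\ep\mu$, so these free solutions can in turn be replaced by $K^\al u$. Hence
\[
|E_s(2\pi)-E_s(0)|\less\ep^2E_s(0)\,.
\]
We iterate this estimate, first with $s^\flat$ in place of~$s$ and then with~$s$. Negative times are treated in the same way.
\end{proof}

\section{Estimates for the linearized resonant operator}\label{S.linear}

We next study the operator $A_u:=3\,\cC(u,u,\cdot)$. A count of derivatives suggests that it has order two, but a commutator structure, familiar from Weinstein's averaging method~\cite{Weinstein}, lowers the order. We call an operator {\em scalar}\/ if it acts in the same way on each component.

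\begin{theorem}\label{T.linear}
Let $u$ be a real adapted free solution. Then
\[
A_u=iN\sa_u+B_u\,,
\]
where $\sa_u\in\Psi$ is scalar, self-adjoint and quadratic in~$u$. The operators $\sa_u$, $[N,\sa_u]$ and $B_u$ are bounded on $\cH^s$ for $|s|\leq2$, with norm $\less\|u\|_r^2$. The symbol $\si_u:=\si(\sa_u)$ vanishes for $|\om|=1$.

Furthermore, let $H:=x^nu$ and $H_2:=x^n\cG Q(u,u)$, and let $\xi(t)$ be the null bicharacteristic of~$L$ issuing from $(e_n,\om)$ at $t=0$, with unit frequency. If the restriction of $H(\xi,\xi)$ to null covectors vanishes to second order along this curve, then
\begin{equation}\label{symbol}
\si_u(\om)=\frac12\int_0^{2\pi}H_2(\xi(t),\xi(t))\,dt\,.
\end{equation}
\end{theorem}

\begin{proof}
With $Q_u:=2Q(u,\cdot)$ and $u_2:=\cG Q(u,u)$ we have
\[
A_uw=\cE\big(Q_u\cG Q_uw+Q_{u_2}w+3Q_3(u,u,w)\big)\,.
\]
By Lemma~\ref{L.fixed}, $|u_2|_j\less\|u\|_{j+r}^2$. By Lemma~\ref{L.adapted}, $Q_u=\al L+S+\bD$, where $S=V_a^*\be^{ab}V_b$ is scalar with $\be^{ab}=O(x^n)$, and $\bD$ is matrix valued. Since $Lw=0$ and $L\cG Q_uw=Q_uw$, this gives
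\[
A_uw=\cE\big((S+\bD)\,\cG\,(S+\bD)w+S_2w+\bD_2w\big)\,.
\]
Here $S_2=V_a^*\be_2^{ab}V_b$, with $\be_2^{ab}=O(x)$, is the scalar second order part of $Q_{u_2}+\al S$, and $\bD_2\in\cD^1$.

Every term is built from periodic coefficients by operations that commute with time translations. Its commutator with $\pd_t$ is thus a sum of terms of the same kind, with one coefficient differentiated. Hence its block between the frequencies $k,k'\in\mathbb Z$ decays in $|k-k'|$ as fast as we need. This has three consequences. The part that changes the sign of the frequency can be put in~$B_u$. Commutation with~$N$ does not raise the order. And a sesquilinear form bounded by $\|v\|_{-1}\|v'\|_0+\|v\|_0\|v'\|_{-1}$, which we will call {\em negligible}, defines an operator of order~$-1$ on all the spaces in question.

Let $w:=\e^{itN}N^{-1}v$ and $w':=\e^{itN}N^{-1}v'$. The remaining part of $A_u$ is $\frac1{2i}N\sa$, where
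\[
\langle\sa v,v'\rangle=\int_0^{2\pi}\Big(\langle\cG(S+\bD)w,(S+\bD^*)w'\rangle+\langle(S_2+\bD_2)w,w'\rangle\Big)\,dt\,.
\]
We write
\[
Sw=\e^{itN}\Xi(t)Nv\,,\qquad\bD w=\e^{itN}b(t)v\,,\qquad\bD^*w=\e^{itN}b'(t)v\,.
\]
The operators $b,b'$ are bounded on $\cH^s$ for $|s|\leq1$, and so are $\Xi$ and $\pd_t\Xi$ by Lemma~\ref{L.comm}(i). That lemma also shows that $\Xi\in\cZ$ and that $\Xi-\Xi^*$ has order~$-1$. The terms $\langle\cG\bD w,\bD^*w'\rangle$ and $\langle\bD_2w,w'\rangle$ are clearly negligible. The term with~$S_2$ is $\int\langle\be_2^{ab}V_bw,V_aw'\rangle\,dt$. It defines a self-adjoint operator $\sa_2\in\Psi$, whose symbol is the integral of that of~$S_2$ along $\xi(t)$ by Egorov's theorem.

For the other terms we compute
\[
\e^{-itN}\cG Sw=\frac1{2i}\int_0^{2\pi}\vt(t-t')\big(1-\e^{-2i(t-t')N}\big)N^{-1}\Xi(t')Nv\,dt'\,.
\]
Integrating the oscillatory term by parts, we find
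\begin{equation}\label{GS}
\e^{-itN}\cG Sw=\big(\Theta(t)+N^{-1}\Theta_1(t)\big)v\,,\qquad\Theta(t):=\frac1{2i}\int_0^{2\pi}\vt(t-t')\,\Xi(t')\,dt'\,,
\end{equation}
with $\Theta_1$ bounded on~$\cH$.

Consider the cross terms $\langle\cG Sw,\bD^*w'\rangle+\langle\bD w,\cG Sw'\rangle$. Up to a negligible form, they correspond to the operator
\[
\frac1{2i}\int_0^{2\pi}(J'^*\,\Xi-\Xi^*J)(t')\,dt'\,,\qquad J(t'):=\int_{t'}^{t'+2\pi}\vt(t-t')\,b(t)\,dt\,,
\]
where $J'$ is defined in the same way using~$b'$. By Lemma~\ref{L.comm}(ii), $J\in\cA$. The integrals of $\vt\langle\bD w,w'\rangle$ and $\vt\langle w,\bD^*w'\rangle$ differ by $O(\|v\|_{-1}\|v'\|_{-1})$, since the coefficient of $\pd_t$ in~$\bD$ is bounded. Thus $JN-NJ'^*$ is bounded, and $J'^*-J$ has order~$-1$. The integrand is therefore $[J,\Xi]$ up to order~$-1$, and the cross terms are negligible by~\eqref{commZ}.

The last term, $\langle\cG Sw,Sw'\rangle$, defines a scalar symmetric operator~$\sa_1$. By~\eqref{GS} and the oddness of~$\vt$,
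\[
\sa_1=\frac1{4i}\iint\vt(t-t')\,N[\Xi(t),\Xi(t')]\,dt\,dt'+\int\big(N(\Xi^*-\Xi)\Theta+N\Xi^*N^{-1}\Theta_1\big)\,dt\,.
\]
By Lemma~\ref{L.comm}(i) and~\eqref{commZ}, this is a bounded operator that depends continuously on $\be^{ab}\in x^{5/2}\cB^r$. Since $n\geq3$, we can approximate $\be^{ab}$ in this norm by smooth functions that vanish near $x=0$. For these, $\sa_1$ is a classical operator of order zero. The formula shows that its principal symbol is bounded by the square of the first jet of the symbol of~$\Xi$ along $\xi(t)$. Hence $\sa_1\in\Psi$, and $\si(\sa_1)(\om)=0$ whenever this jet vanishes.

We set $\sa_u:=-\frac12(\sa_1+\sa_2)$, which gives~\eqref{symbol}. If $|\om|=1$, the bicharacteristic lies over $\{x=0\}$, where $\be^{ab}$, $d\be^{ab}$ and $\be_2^{ab}$ vanish, so $\si_u(\om)=0$.
\end{proof}

In particular $|\Real\langle A_uz,z\rangle|\less\|u\|_r^2\|z\|_0^2$. By polarization, $\cC(u_1,u_2,\cdot)$ has the same structure for adapted $u_1,u_2$. By equivariance, so does
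\[
A_u^K:=[\cL_K,A_u]=6\,\cC(\cL_Ku,u,\cdot)\,.
\]
As $\sa_u$ is scalar, $[K,A_u]$ has order one. Since $\Psi_0$ is generated by the $KN^{-1}$ and operators of order~$-1$, we conclude that
\begin{equation}\label{BA}
[B,A_u]\text{ is bounded for every matrix $B$ with entries in }\Psi_0\,.
\end{equation}

\section{The time delay}\label{S.delay}

We call a free solution $u$ {\em transverse traceless}\/ (TT) if $H=x^nu$ satisfies $H^{AB}X_B=0$, $\tr H=0$ and $\pd_AH^{AB}=0$. Such a solution is adapted, and the restriction of $-H$ to $\{\rho=1\}$ is a TT solution of the linearized Einstein equations on AdS. It is {\em time symmetric}\/ if it is invariant under $X^0\mapsto-X^0$.

Our first wave is the lowest mode~$\phi$ defined by
\[
x^n\phi:=\Real\big[\rho^n\zeta^{-n-2}(K_1\otimes K_2+K_2\otimes K_1)\big]\,,\qquad K_i:=K_{Ze_i}=\zeta e_i-X_iZ\,.
\]
Its components are combinations of $\rho^n\zeta^{-n}$, $\rho^nX_i\zeta^{-n-1}$, $\rho^nX_1X_2\zeta^{-n-2}$ and their conjugates, so it is free. One checks directly that it is TT and time symmetric.

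The next result is a perturbative form of the positivity of the gravitational time delay~\cite{GW}. The elliptic equation in the proof is the one that governs shock waves in AdS~\cite{HI}.

\begin{proposition}\label{P.delay}
$\si_\phi(0)\neq0$.
\end{proposition}

\begin{proof}
Let $\ell:=e_n+e_{n+1}$ and $\underline\ell:=\frac12(e_n-e_{n+1})$. We write $X=\la\ell+\te\underline\ell+X'$, where $X'\in\RR^{1,n-1}$ is orthogonal to both vectors, so that $\square_\eta=2\pd_\te\pd_\la+\square'$. The bicharacteristic with $\om=0$ is $y=e_n\cos t$. It consists of the two null lines $X=\pm e_0+\la\ell$, and the symbols of $K_1$ and $K_2$ vanish along it. So~\eqref{symbol} applies. Along these lines $H_2(\xi,\xi)=R^2H_2(\ell,\ell)$ and $|dt|=R^{-2}|d\la|$. It is thus enough to show that $\int H_2(\ell,\ell)\,d\la<0$ on each of them.

Let $H:=x^n\phi$, $k:=H(\ell,\cdot)$ and
\[
\ka:=H(\ell,\ell)=2X_1X_2\,\rho^n\Real\zeta^{-n-2}\,.
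\]
The linearization of $\ell_A\Ga^A_{CD}$ is $\Ga_{CD}:=\frac12\pd_\la H_{CD}-\pd_{(C}k_{D)}$, and by~\eqref{Bochner}
\begin{equation}\label{H2}
\square_\eta H_2(\ell,\ell)=-H\cdot\pd\pd\ka+2\,\Ga\cdot\Ga\,.
\end{equation}
We correct the eikonal function~$\te$ to first order. Let $\te_1$ be the quadratic polynomial in~$\te$ with
\[
\pd_\te^j\te_1\big|_{\te=0}=-\frac12\int_{-\infty}^\la\pd_\te^j\ka\big|_{\te=0}\,d\la\,,\qquad j=0,1,2\,.
\]
On $\{\te=0\}$ we have $\zeta=\la-iX^0$. So each integrand is the real part of a rational function of~$\la$ that is $O(|\la|^{j-n-2})$ and has a single, nonreal pole. Its integral over the real line vanishes, and hence $\pd_\te^j\te_1=O(|\la|^{j-n-1})$ at both ends. Since $2\pd_\la\te_1+\ka=O(\te^3)$ and $\square_\eta\ka=0$, we also have $\square_\eta\te_1=O(\te^2)$. Set
\[
\Sigma:=\pd\pd\te_1-\Ga\,,\qquad\cK:=H_2(\ell,\ell)+2k\cdot\pd\te_1+\pd\te_1\cdot\pd\te_1\,.
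\]
Using~\eqref{H2} and $\square_\eta k=0$, on $\{\te=0\}$ we obtain the Raychaudhuri equation
\begin{align}
\tfrac12\square_\eta\cK&=H\cdot\pd\pd\pd_\la\te_1+\Ga\cdot\Ga+(\pd_\la H-2\Ga)\cdot\pd\pd\te_1+\pd\pd\te_1\cdot\pd\pd\te_1\notag\\
&=\Sigma\cdot\Sigma+\pd_\la(H\cdot\pd\pd\te_1)\,.\label{Ray}
\end{align}
There $\Sigma(\ell,\cdot)=\pd(\pd_\la\te_1+\frac12\ka)=0$. Also $\Sigma(X,\cdot)=0$, because $\te_1$ is homogeneous of degree one and $HX=0$. Hence $\Sigma\cdot\Sigma$ is the squared norm of the restriction of~$\Sigma$ to the spacelike subspace $X'^\perp\subset\RR^{1,n-1}$. It is not identically zero: on the two lines,
\[
\Sigma_{12}=\Big(\frac1{n+1}+\frac n2-1\Big)\Real\zeta^{-n-1}\,.
\]

Let $I(X'):=\int\cK|_{\te=0}\,d\la$, which is homogeneous of degree one. By~\eqref{pdA}, locally uniformly in~$X'$, the function $\cK$ and its $X'$-derivatives are $O(|\la|^{-n})$, while $\pd_\te\cK=O(|\la|^{1-n})$. Integrating~\eqref{Ray}, on each sheet of the hyperboloid $X'\cdot X'=-1$ we get
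\[
\De I-(n-1)I=2\int\Sigma\cdot\Sigma\,d\la\geq0\,.
\]
On the hyperboloid, $R^2=\la^2+(X^0)^2$, $|H|+|H_2|\less R^{-n}$ and $|\pd\ka|\less R^{1-n}$. Integrating from the nearer end, $|\pd\te_1|\less R^{2-n}$. Hence $|\cK|\less R^{-2}$, and $I$ tends to zero at infinity. By the strong maximum principle, $I<0$. Finally, $\te_1$ contains the factor $X_1X_2$, so $\cK=H_2(\ell,\ell)$ on the two lines.
\end{proof}

Let $U_\La$ be the isometry that multiplies $\ell$ by~$\La$ and $\underline\ell$ by $1/\La$, acting on solutions by push-forward, and let $D$ be its generator. It preserves the slices $t\in\pi\mathbb Z$. On $\{t=0\}$ it is the contraction by the factor~$\La$ in stereographic coordinates of $\Sph^{2n+1}$ centered at~$e_n$. These coordinates extend to a Minkowski patch, in which the Killing fields
\[
P_\mu:=K_{\underline\ell e_\mu}\,,\qquad0\leq\mu\leq n-1\,,
\]
are translations. Hence the symbols of $B_\mu:=P_\mu(iN)^{-1}\in\Psi_0$ are nonzero multiples of $1,\om_1,\dots,\om_{n-1}$. We write $A_\phi^D=iN\sa^D+{}$(a bounded operator) as in Theorem~\ref{T.linear}.

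\begin{lemma}\label{L.indep}
The functions $\si(\sa^D),\si(B_0),\dots,\si(B_{n-1})$ are linearly independent.
\end{lemma}

\begin{proof}
We have $A_{U_\La\phi}=U_\La A_\phi U_\La^{-1}$, and $U_\La$ multiplies covectors at~$e_n$ by~$\La$. Since $A_\phi$ has order one, $\si_{U_\La\phi}=\La^{-1}\si_\phi$. Differentiating at $\La=1$ gives $\si(\sa^D)=\pm\si_\phi$. This function vanishes for $|\om|=1$ but not for $\om=0$, so it is not affine.
\end{proof}

\section{Growth of the stress tensor}\label{S.growth}

We can now prove Theorem~\ref{T.main}. The argument has five steps.\smallskip

\noindent{\em The probe.} Let $\vp$ be a nonzero smooth real scalar free solution with $\pd_t\vp(0)=0$ and $\vp(0)$ supported near~$e_n$. Set $P^2:=P^\mu P_\mu$, $\pi^{\mu\nu}:=P^2\eta^{\mu\nu}-P^\mu P^\nu$ and
\[
\chi^{\mu\nu}:=\Big(\pi^{\mu1}\pi^{\nu2}+\pi^{\mu2}\pi^{\nu1}-\frac2{n-1}\pi^{12}\pi^{\mu\nu}\Big)x^n\vp\,,
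\]
so that $P_\mu\chi^{\mu\nu}=0$ and $\chi^\mu{}_\mu=0$. With $\sx_\mu:=X_\mu/(\underline\ell\cdot X)$, we define
\[
x^n\psi:=\big((P^2)^2\chi^{\mu\nu}\big)\,(e_\mu-\sx_\mu\underline\ell)\otimes(e_\nu-\sx_\nu\underline\ell)\,.
\]
One has $P_\mu\sx_\nu=\eta_{\mu\nu}$. Therefore $P_\mu\xi^\mu=0$ implies
\[
P^2(\sx_\mu\xi^\mu)=\sx_\mu P^2\xi^\mu=K_{e_\mu e_\nu}P^\nu\xi^\mu\,.
\]
Using this identity twice, we see that all the components of~$\psi$ are obtained by applying Killing fields to~$\vp$. So $\psi$ is a smooth free solution. It is TT and time symmetric, and $\psi(\underline\ell,\cdot)=0$. The last property ensures that no component is amplified by the matrix~$U_\La$. Since the Cauchy data of a scalar solution are rescaled as $\La^n\vp(\La\,\cdot)$ in dimension $2n+1$, we get $\|U_\La\psi\|_j\less\La^{j+1/2}$ for $j\geq0$.

To detect the part of a solution that is not pure gauge, let
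\[
\mathsf D^{(i)}:=\underline\ell\,K_{e_0e_i}+e_0K_{e_i\underline\ell}+e_iK_{\underline\ell e_0}\,,\qquad\sw u:=N^{-2}\mathsf D^{(1)}_A\mathsf D^{(2)}_Bu^{AB}\,.
\]
The entries of $\sw$ are in~$\Psi_0$. Since $X^A\mathsf D^{(i)}_A=0$, Equation~\eqref{puregauge} and Lemma~\ref{L.trace} yield
\begin{equation}\label{wtilde}
\|\sw u\|_0\less\|\widetilde u\|_0+\|u\|_{-1}\,.
\end{equation}
On the probe, $\sw U_\La\psi=\La^2N^{-2}U_\La q(P)\vp$, where $q$ is a homogeneous polynomial with $q(1,0,\dots,0)\neq0$.\smallskip

\noindent{\em The solution.} We fix $r_1$ larger than the total loss of derivatives in the results above. We then fix~$p$ so large that $s:=p+r_1$ satisfies $s^\flat+r_1\leq p$. Both depend only on~$n$. For a large parameter~$\ga$ we take
\[
\La:=\ga^2\,,\qquad\ep:=\ga^{-m-r_2}\,,\qquad u^*:=\phi+\La^{-p-1/2}U_\La\psi\,,
\]
where $r_2$ is large and depends only on~$n$. All the powers of~$\ga$ that multiply~$\ep$ in the error terms below have exponent smaller than $m+r_2$. We denote by $o(1)$ quantities that tend to zero as $\ga\to\infty$, uniformly in time.

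We apply Theorem~\ref{T.data}, with an even order $m'=m+r$, to
\[
f\lin:=\ep\,U_{1/\ga}u^*=\ep\,(U_{1/\ga}\phi+\ga^{-2p-1}U_\ga\psi)\,.
\]
The isometries $U_\ga^{\pm1}$ magnify Killing fields by at most~$\ga$, so they increase the norm $|\cdot|_j$ by a factor $O(\ga^{j+r})$. Hence we obtain a compatible jet $f'(0)$ that satisfies the constraints, with $|f'(0)|_{m+r}=o(1)$. The boosted jet $f(0):=U_\ga f'(0)$ satisfies $|\ep^{-1}f(0)-u^*(0)|_{s+1}=o(1)$. By Theorem~\ref{T.lifespan}, there is $\tau_0>0$ such that the solution~$f$ exists for $|t|\leq4\pi\tau_0\ep^{-2}$, with
\[
\|f(t)\|_{p+j}\less\ep\La^j\,,\qquad0\leq j\leq r_1\,.
\]
By Proposition~\ref{P.local}, it keeps its initial regularity. We let $g$ be the Einstein metric associated by Theorem~\ref{T.back} with $f'=U_{1/\ga}f$. Item~(i) of Theorem~\ref{T.main} follows from~\eqref{local} applied to~$f'$, and item~(ii) holds because $|f'|_r\less\ep\ga^r$.

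Let $\ep u^j$ be the free solutions given by Proposition~\ref{P.period} for~$f$, and let $\tau:=j\ep^2\leq\tau_0$. Then $u^0=u^*+o(1)$ in $\cH^{p+3}$, and
\begin{equation}\label{ubounds}
\|u^j\|_p\less1\,,\qquad\|u^j\|_{p+1}\less\La\,,\qquad\|u^j-\phi\|_{p-r}\less\tau+o(1)\,,
\end{equation}
the last bound being a consequence of~\eqref{recursion}. By Lemmas~\ref{L.adapted}(i) and~\ref{L.physical}(i) and by~\eqref{f-u}, $u^j$ differs from an adapted free solution $u'^j$ by $O(\ep\La^{2r_1})$ in $\cH^{s-r}$. We abbreviate $A:=A_{u'^j}$ and $A^K:=A^K_{u'^j}$.\smallskip

\noindent{\em Evolution of the Killing derivatives.} We set
\[
w:=\cL_E^pu^j\,,\qquad z_K:=\La^{-1}\cL_Kw\,,
\]
and mark with a superscript~$+$ the value at step $j+1$. By~\eqref{ubounds}, $\|w\|_0\less1$, $\|z_K\|_0\less1$ and $\|z_K\|_{-1}=o(1)$.

We replace $u^j$ by $u'^j$ in the cubic term of~\eqref{recursion}, apply $\cL_K\cL_E^p$ and use the Leibniz rule. By Theorem~\ref{T.linear}, the terms in which no argument receives more than $p-1$ derivatives are $O(1)$. The others are $A\cL_Kw$, $A^Kw$ and $pA^E\cL_K\cL_E^{p-1}u^j$, up to $o(1)$. The last one is $O(\|\cL_Kw\|_0+1)$. Hence, in~$\cH$,
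\begin{equation}\label{zK}
z_K^+-z_K=\ep^2\big(Az_K+\La^{-1}A^Kw+O(\|z_K\|_0)+o(1)\big)\,.
\end{equation}
The symmetric part of~$A$ is bounded. So if $z^+-z=\ep^2(Az+h)$, where $\|z\|_1$ and $\|h\|_0$ are $O(\La)$, then
\begin{equation}\label{step}
\big|\|z^+\|_0^2-\|z\|_0^2\big|\less\ep^2\big(\|z\|_0^2+\|z\|_0\|h\|_0+o(1)\big)\,.
\end{equation}
Together with~\eqref{BA}, this shows that for any matrix~$B$ with entries in~$\Psi_0$,
\begin{equation}\label{cont}
\|Bz_E\|_0^2=\|Bz_E\|_0^2\big|_{j=0}+O_B(\tau)+o(1)\,.
\end{equation}

Given $\ka>0$, choose $B\in\Psi_0$ with $\|\sa^D-B\|\leq\ka$. By~\eqref{ubounds} and Theorem~\ref{T.linear},
\[
\La^{-1}A^Dw=Bz_E+O(\ka+\tau)+o(1)\,.
\]
Then~\eqref{zK} and~\eqref{BA} imply that $z:=z_D-\tau Bz_E$ satisfies
\[
z^+-z=\ep^2\big(Az+O(\|z\|_0+\ka)+O_B(\tau)+o(1)\big)\,.
\]
At $j=0$ we have $z=o(1)$, because $\cL_D$ commutes with~$U_\La$. By~\eqref{step} and Gr\"onwall's inequality,
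\begin{equation}\label{zD}
\|z_D-\tau Bz_E\|_0\leq C\ka\tau+C_B\tau^2+o(1)\,.
\end{equation}
Notice also that $z_{P_\mu}=B_\mu z_E+o(1)$.

At $j=0$, $\sw z_E$ equals $\La^{1/2-p}N^{p-1}U_\La q(P)\vp$ up to a phase and an error $o(1)$. This is a fixed profile concentrating at~$e_n$. Therefore, for every $B'\in\Psi$,
\[
\lim_{\ga\to\infty}\|B'\sw z_E\|_0^2\big|_{j=0}=\int|\si(B')|^2\,d\mathfrak m\,.
\]
Up to normalization, $\mathfrak m$ is the image of the measure $|\xi|^{2p}|q(|\xi|,\xi')|^2|\widehat\vp(\xi)|^2d\xi$ on $\RR^{2n+1}$ under $\xi\mapsto\om=\xi'/|\xi|$, where $\xi':=(\xi_1,\dots,\xi_{n-1})$ and $\widehat\vp$ is the Fourier transform of $\vp(0)$ in the Minkowski patch. Since $\widehat\vp$ is analytic and $q\neq0$, $\mathfrak m$ has full support. By Lemma~\ref{L.indep} there is $c>0$ such that
\[
\|\tau\si(\sa^D)+b^\mu\si(B_\mu)\|_{L^2(\mathfrak m)}\geq c\,(\tau+|b|)\qquad\text{for all }b\in\RR^n\,.
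\]
Combining this with~\eqref{cont} and~\eqref{zD}, we obtain
\[
\|\sw z_{D+b^\mu P_\mu}\|_0\geq\big(c-C\ka-C_B\tau^{1/2}\big)(\tau+|b|)-o(1)(1+|b|)\,.
\]
We now fix~$\ka$ small, then~$B$, and then a small $\tau_1>0$, all independent of~$\ga$. We take $j:=\lfloor\tau_1\ep^{-2}\rfloor$ and $T:=2\pi(j+1)$. By~\eqref{wtilde}, for large~$\ga$,
\begin{equation}\label{lowerD}
\|(D+b^\mu P_\mu)\widetilde w\|_0\gtrsim\La\,(1+|b|)\qquad\text{for all }b\in\RR^n\,.
\end{equation}

\noindent{\em Loss of focusing.} For a boundary point~$o$, let $K_o$ be the image of $K_{\ell e_0}$ under a time translation and a rotation that take $(0,e_n)$ to~$o$. We claim that if a Killing field~$K$ of unit size vanishes at~$o$, then
\begin{equation}\label{Garding}
\|Kv\|_0^2\less\|K_ov\|_0\|v\|_1+\|v\|_0^2\,.
\end{equation}
It suffices to consider $o=(0,e_n)$. Then $K_o=\pm(1-y_n)\pd_t$ at $t=0$, so it acts as $\pm iN(1-y_n)$. The coefficients of~$K$ at $t=0$ are $O((1-y_n)^{1/2})$. Hence $\|Kv\|_0^2$ is controlled by $\|v\|_0^2$ and
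\[
\int_{\Sph^{2n+1}}(1-y_n)|dv|^2=\Real\langle N(1-y_n)v,Nv\rangle+O(\|v\|_0^2)\,,
\]
which proves~\eqref{Garding}.

The fields $D+b^\mu P_\mu$ are the conjugates of~$D$ by translations, so their zeros are dense in the boundary. Since $\|\widetilde w\|_0\less1$ and $\|\widetilde w\|_1\less\La$, the estimates~\eqref{lowerD} and~\eqref{Garding} give
\begin{equation}\label{lowerK}
\|K_o\widetilde w\|_0\gtrsim\La\qquad\text{for every boundary point }o\,.
\end{equation}

\noindent{\em Transfer to the boundary.} Fix an integer $1\leq k\leq2m/3$ and let $K:=K_o$. Let $J:=\int\chi(t)\,\e^{th\cL_K}dt$, where $\chi\in C^\infty_0(\RR)$ has integral one and vanishing moments of orders $1,\dots,k-1$. Then $\|\cL_KJw\|_0\less1/h$. Taking $h:=C/\La$ with $C$ large, \eqref{lowerK} and Lemma~\ref{L.physical}(ii) imply that
\[
\|\cL_K(1-J)\cL_E^p\,\cT[u'^j]\|_{C^r}\gtrsim1\,.
\]
By~\eqref{f-u}, $\cT[f]=\ep\,\cT[u'^j]+o(\ep)$ in $C^{p+r+1}(\Omega)$. Applying Taylor's formula to $1-J$, we get
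\begin{equation}\label{lowerT}
\|\cL_{K_o}^{k+1}\cL_E^p\,\cT[f]\|_{C^r(\Omega)}\gtrsim\ep\La^k\,.
\end{equation}

Any isometry~$\Phi$ has a Cartan decomposition $\Phi=\Phi_1\Phi_0\Phi_2$. Here $\Phi_1,\Phi_2$ are isometries of the Einstein cylinder, and the boost $\Phi_0$ divides $\ell$ by~$\Ga$ and $\ell':=e_0+e_1$ by~$\Ga'$, with $\Ga\geq\Ga'\geq1$. Thus $\Phi$ magnifies Killing fields by at most~$\Ga^2$, and for a suitable~$o$ the field $\Phi_*K_o$ has size $O(\Ga'/\Ga)$. Pushing~\eqref{lowerT} forward, and absorbing $p$ into~$r$,
\begin{equation}\label{final}
\|\Phi_*\cT[f]\|_{C^{k+r}(\Phi(\Omega))}\gtrsim\ep\,\Ga^{-r}\,(\La\Ga/\Ga')^k\,.
\end{equation}
The stress tensor of~$g$ corresponds to $\Phi=U_{1/\ga}$, which preserves~$\Omega$ and has $\Ga=\ga$, $\Ga'=1$. The right hand side is then $\ga^{3k-m-r_2-r}$, which proves item~(iii).

For item~(iv), observe that~\eqref{final} is at least $\ep\La^{k-r}=\ga^{2k-m-r_2-2r}$ when $\Ga\leq\La$. When $\Ga\geq\La$ we use the first wave instead. Let $K:=(\Phi_2^{-1})_*K_{\ell\ell'}$, so that $\Phi_*K$ has size $O(1/\Ga)$. On the null cone,
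\[
\cT[\phi]=-2\Real\big[\zeta^{-n-2}(\zeta\,dX_1-X_1\,d\zeta)(\zeta\,dX_2-X_2\,d\zeta)\big]\neq0\,.
\]
As a matrix, $K^2=0$ and $KZ\neq0$. Since $n+2>4$, the pullback of $\cT[\phi]$ by $\e^{hK}=1+hK$ tends to zero almost everywhere as $h\to\infty$. It is therefore not a polynomial in~$h$, and $\cL_K^k\cT[\phi]\neq0$. These fields~$K$ form a compact set, and $\ep^{-1}\cT[f]=\cT[\phi]+O(\tau_1)$ in $C^0(\Omega)$ by~\eqref{ubounds}. Integrating against test tensors, we conclude that $\|\cL_K^k\cT[f]\|_{C^0(\Omega)}\gtrsim\ep$, provided $\tau_1$ was chosen small enough in terms of~$m$. Hence
\[
\|\Phi_*\cT[f]\|_{C^k(\Phi(\Omega))}\gtrsim\ep\,\Ga^{k-r}\geq\ep\La^{k-r}
\]
in this case too. Taking $\ga$ large, Theorem~\ref{T.main} follows.

\section{Back to the Einstein equations}\label{S.back}

It remains to justify the propagation of the constraints. The proof only uses Sections~\ref{S.cone} and~\ref{S.Sobolev}.

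\begin{theorem}\label{T.back}
Let $f$ be a solution given by Proposition~\ref{P.local} such that $W$, $\cF$ and their first time derivatives vanish at $t=0$. Then $W=0$, $\cF=0$ and $G=-d\varrho^2+\varrho^2g$, where $g$ solves~\eqref{Einstein} and is asymptotically AdS of order $s-r$. The $\cB^j$ norm of $x^{2-n}(g-g_0)$ is controlled by $|f|_{j+r}$, and the stress tensor is $\cT[f]$.
\end{theorem}

\begin{proof}
By~\eqref{Bochner} and the Bianchi identity, $\square_GW+\Ric(G)W=0$. The components of~$W$ are homogeneous of degree~$-1$, and at $R=1$ we have $W=x^{n-2}W'$ with $W'\in\cB^{s-r}$. By~\eqref{Kelvin} with $d=n-1$, $W'$ solves the conformal wave equation on $\RR\times\Sph^{2n-1}$, perturbed by an operator in $x\cD^2$ with scalar principal part. Now $\{x=0\}$ has codimension $n\geq3$, so $W'$ has finite energy and Hardy's inequality holds. The energy estimate gives $W=0$, and hence $G$ is Ricci flat.

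The Euler field $X^A\pd_A$ is a homothety of~$G$. Therefore $\cF$ is closed and coclosed, and it satisfies a linear wave equation with a curvature term. Its components have degree zero, and $\cF':=x^{-n}\cF\in x^{-2}\cB^{s-r}$ solves $L_f\cF'=\bD\cF'$. In particular, $x^2L\cF'$ is $x$ times a second order operator in the~$V_a$ applied to~$\cF'$. Repeated use of Lemma~\ref{L.fixed}(iii) shows that $\cF'\in\cB^{s-r}$, and the energy estimate gives $\cF=0$.

It follows that $G_{AB}X^AdX^B=-\varrho\,d\varrho$ with $\varrho^2:=-G_{AB}X^AX^B$. So $G$ is a cone over an Einstein metric~$g$. With $h:=G-\eta=-H+O(x^{2n})$, on $\{R=1\}$ we have
\[
\varrho^2g=-dt^2+|dy|^2+d\varrho^2+h_{AB}\,dY^AdY^B\,,\qquad\varrho^2=x^2-h(Y,Y)\,.
\]
By Lemma~\ref{L.adapted}(i), $h(Y,Y)=O(x^{n+2})$, so $\varrho=x(1+O(x^n))$. This gives the estimate, and shows that the stress tensor is the trace-free part of $\cT[f]$. Finally, the boundary identity $fY=\frac12Y\tr f$ implies that $\cT[f]$ is trace free.
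\end{proof}

\appendix

\section{Construction of compatible data}\label{A.data}

\begin{theorem}\label{T.data}
Let $\phi,\psi$ be smooth, time symmetric TT free solutions and let $m'$ be a large even integer. Set $f\lin:=\ep(U_{1/\ga}\phi+cU_\ga\psi)$ with $|c|\leq1$. If $\ga$ is large and $\ep\leq\ga^{-m'-r}$, there is a jet $f(0)$ that satisfies~\eqref{eqf} and~\eqref{constraints} to order $m'-r$, with
\[
|f(0)-f\lin(0)|_j\less\ep^2\ga^{m'+j+r}\qquad\text{for }j\leq m'-r\,.
\]
\end{theorem}

We use the weighted H\"older spaces $C^k_a:=x^aC^{k,1/2}$ on $\{t=0\}$, defined with the hyperbolic metric $x^{-2}(dt^2+|dy|^2+dx^2)$. By~\cite[Theorem~C and Propositions~D and~E]{Lee}, the following operators, which have trivial $L^2$ kernel, are isomorphisms $C^k_a\to C^{k-2}_a$:
\begin{itemize}
\item on the hyperbolic manifold $\Sph^1\times M$, the Lichnerowicz operator $\De_L+2n$ for $0<a<n$;
\item on the same manifold, $\nabla^*\nabla+n$ on 1-forms and $\nabla^*\nabla+n+1$ on functions, for $-1<a<n+1$;
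\item on the hyperbolic space~$M$, $\nabla^*\nabla+n$ on functions, for $-1<a<n$.
\end{itemize}
The substitution $t\to it$ shows that the Lorentzian versions of the operators on $\Sph^1\times M$ are isomorphisms on time-independent tensors. We call these the static operators.

\begin{proof}
A subscript~$j$ will denote the $j^{\text{th}}$ time derivative at $t=0$. Let $a:=n-\frac14$ and $k:=m'+3$. We look for a time symmetric metric $g=g_0+h$ and functions $X^A=Y^A/x+\xi^A$ with the parity of~$Y^A$, where $h$ and $\xi$ are polynomials in~$t$ with coefficients
\[
h_0,\dots,h_{m'}\in C^k_a\,,\qquad h_{m'+1}\in C^{k-1}_{a-1}\,,\qquad\xi_0,\dots,\xi_{m'-1}\in C^k_{a-1}\,.
\]
Let $\mathsf W_\mu:=g_{\mu\nu}g^{\al\be}(\Ga(g)-\Ga(g_0))^\nu_{\al\be}$ be the DeTurck form, and let $\Ein$ be the trace reversal of $\Ric(g)+ng$. We impose, for $j\leq m'-1$,
\begin{gather}
\big(\Ric(g)+ng-\nabla_{(\mu}\mathsf W_{\nu)}\big)_j=0\,,\qquad\big((\square_g-n-1)X^A\big)_j=0\,,\label{jets1}\\
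x^{-2}\Ein^{tt}_{m'}=0\,,\qquad\mathsf W_{m'}=0\,.\label{jets2}
\end{gather}
The left hand sides take values in $C^{k-2}_a$, $C^{k-2}_{a-1}$, $C^{k-2}_a$ and $C^{k-1}_a$, respectively.

The linearization at zero has a bounded right inverse that commutes with rotations. Indeed, the first equation in~\eqref{jets2} is the Hamiltonian constraint. We solve it by taking $h_{m'}$ to be a function times the metric of~$M$, which leads to $\nabla^*\nabla+n$. The time component of the second equation vanishes by parity, and its spatial components determine the mixed components of $h_{m'+1}$ algebraically. The equations~\eqref{jets1} are then triangular, with the static operators on the diagonal, and are solved by descending induction on~$j$.

The TT tensor $h\lin$ induced on AdS by $-x^nf\lin$ solves the linearized system with $\xi=0$. We measure unknowns and sources in the norm
\[
\sum_j\sum_{|\be|\leq m'}\ga^{-j-|\be|}\,\|\mathsf R^\be(\cdot)_j\|\,,
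\]
where $\mathsf R^\be$ are Lie derivatives along rotations and each term is taken in the corresponding H\"older space. Since $U_\ga^{\pm1}$ are isometries of the slice that change~$x$ and the Killing fields by factors of at most~$\ga$, the norm of $h\lin$ is $O(\ep\ga^n)$. By the Leibniz rule, the nonlinear terms have Lipschitz constant $O(\ga^2\de)$ on the ball of radius~$\de$. The right inverse has norm $O(\ga^{m'+1})$, because it is bounded without the weights~$\ga^{-j}$. The contraction principle yields a solution at distance $O(\ka)$ from $(h\lin,0)$, where $\ka:=\ep^2\ga^{m'+r}$. It is small even without the weights.

We claim that $\mathsf W_j=0$ for all $j\leq m'$. The Bianchi identity to order $m'-1$ only involves $\Ein_j$ with $j\leq m'-1$ and $\Ein^{t\mu}_{m'}$. The latter vanishes by~\eqref{jets2} and parity, and the former are expressed in terms of~$\mathsf W$ by~\eqref{jets1}. As $\mathsf W_{m'}=0$, we get a homogeneous linear system of second order for $\mathsf W_0,\dots,\mathsf W_{m'-1}$. For $h=0$ it is triangular, with the static operator on 1-forms on the diagonal. It is therefore injective for small~$h$, which proves the claim.

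Thus, to order $m'-1$, the cone $G:=-d\varrho^2+\varrho^2g$ is Ricci flat and the functions $\varrho X^A$ are harmonic. Using them as coordinates,
\[
H^{AB}=g(dX^A,dX^B)-X^AX^B-\eta^{AB}\,,
\]
and Bochner's formula gives, to order $m'-2$,
\[
\square_gH^{AB}=2\,\langle\nabla^2X^A-X^Ag,\,\nabla^2X^B-X^Bg\rangle_g\,.
\]
Let us write $F=O(x^b\ka)$ if $|x^{-b}F|_j\less\ka\ga^j$ at $t=0$ for $j\leq m'-r$, allowing the exponent~$r$ in~$\ka$ to increase. With $H\lin:=x^nf\lin$, the last two formulas show that
\[
H-H\lin=O(x^{a-2}\ka)\,,\qquad\square_{g_0}(H-H\lin)=O(x^{2a-2}\ka)\,.
\]
Since $a-2>0$ and $2a-2>n$, Lemma~\ref{L.fixed}(iii) improves the first bound to $H-H\lin=O(x^n\ka)$.

Finally, the coordinates $(t,y)$ defined by the functions~$X^A$ differ from the original ones by $O(x^a\ka)$, and by parity they have the same slice $\{t=0\}$. Since $a>2$ and $x^2\pd_y$ is a combination of the~$V_i$, the bound for $H-H\lin$ persists in the new coordinates. There, \eqref{eqf} and~\eqref{constraints} hold to order $m'-r$ by construction.
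\end{proof}

\section{Some commutator estimates}\label{A.comm}

For odd~$n$ the function $x^n$ is not smooth on the sphere, so we need a substitute for the pseudodifferential calculus. Let $\cA$ and $\cZ$ be the spaces of operators on~$\cH$ for which the norms
\begin{align*}
\|B\|_\cA&:=\|B\|+\|[N,B]\|+\sup_{i,t}\|[\hat y_i(t)N,B]\|\,,\\
\|\Xi\|_\cZ&:=\|\Xi\|+\sup_{\|B\|_\cA\leq1}\|[\Xi,BN]\|
\end{align*}
are finite. Both are Banach algebras, invariant under adjoints, complex conjugation and conjugation by~$\e^{itN}$. Since $1$ and $\hat y_i(t)$ are in~$\cA$, we have $\cZ\subset\cA$. The identity
\[
[\hat y_i,BN]=[\hat y_iN,B]+\hat y_i[B,N]+B[\hat y_i,N]
\]
shows that $\hat y_i(t)\in\cZ$, and hence $\Psi_0\subset\cZ$. From $[\Xi,B]N=[\Xi,BN]-B[\Xi,N]$ and its adjoint we get
\begin{equation}\label{commZ}
\|[\Xi,B]N\|+\|N[\Xi,B]\|+\|B\,\Xi N-N\Xi B\|\less\|\Xi\|_\cZ\|B\|_\cA\,.
\end{equation}
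The Fourier argument in the next proof is classical in the theory of operator Lipschitz functions; see~\cite{AP}.

\begin{lemma}\label{L.comm}
The following statements hold:
\begin{enumerate}
\item Let $\be\in x^{5/2}\cB^r$ and $B\in\Psi_0$. Then $\Xi:=\be B\in\cZ$, and $[N,\Xi]$ is bounded on $\cH^s$ for $|s|\leq1$. If $\be$ and the principal symbol of~$B$ are real, $(\Xi-\Xi^*)N$ is bounded. All these norms are at most $C_B|x^{-5/2}\be|_r$.
\item Let $\bD,\bD'\in\cD^1$ have coefficients in $\cB^1$ on a bounded time interval~$I$. With $w:=\e^{itN}N^{-1}v$ and $w':=\e^{itN}N^{-1}v'$, the formula
\[
\langle Bv,v'\rangle:=\int_I\langle\bD w,\bD'w'\rangle\,dt
\]
defines an operator $B\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using polar coordinates near the boundary and cutoff functions, we write $\be(y)=F(x^2,y)$. Here $F(h,y)$ is compactly supported in $\RR\times\RR^n$, vanishes for $h<0$, and satisfies $|(h\pd_h)^j\pd_y^\al F|\less h^{5/4}$. Therefore
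\[
|\widehat F(\xi_0,\xi)|\less(1+|\xi_0|)^{-9/4}(1+|\xi|)^{-n-2}\,.
\]
By Duhamel's formula, $\|\e^{i(\xi_0x^2+\xi\cdot y)}\|_\cZ\less1+|\xi_0|+|\xi|$. Fourier inversion then gives $\be\in\cZ$. Since $\be$ is of class $C^2$ on the sphere, $N[N,\be]+[N,\be]N=[N^2,\be]$ maps $\cH^1$ to~$\cH$. So $[N,\be]$ is bounded on~$\cH^1$, and on $\cH^s$ for $|s|\leq1$ by duality and interpolation. Finally, $\Xi-\Xi^*=[\be,B]+(B-B^*)\be$, and~\eqref{commZ} completes the proof of~(i).

The operator in~(ii) is clearly bounded. For a Killing field~$K$, integration by parts shows that
\[
\int_I\big(\langle\bD Kw,\bD'w'\rangle+\langle\bD w,\bD'Kw'\rangle\big)\,dt
\]
is a sum of terms involving $[K,\bD]$, $[K,\bD']$ and the divergence of~$K$, plus boundary terms at the ends of~$I$. All of them are $O(\|v\|\|v'\|)$. Taking for~$K$ the fields that act as $iN$ and $iN\hat y_i(t)$, we conclude that $B\in\cA$.
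\end{proof}

\end{document}
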